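# Free algebras of modular forms on arithmetic ball quotients: the maximal dimension is seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang and Williams conjectured that an algebra of modular forms on U(n,1) is never free when n > 5. We disprove this: the algebra for U(n,1;ℤ[ω]) is free for 2 ≤ n ≤ 7. We then prove the corrected statement. No arithmetic lattice has a free algebra when n ≥ 8, and for n = 6, 7 every example is conjugate to a subgroup of U(n,1;ℤ[ω]). We also deduce the rationality of the two moduli spaces of Eisenstein K3 surfaces left open by Ma, Ohashi and Taki.

## 1. Introduction

Let n ≥ 2, let 𝒞 be the cone of negative vectors in ℂ^{n,1}, and let 𝔹 = 𝒞/ℂ^× be the ball. Let Γ ⊂ U(n,1) be a lattice. We call Γ arithmetic if its image in PU(n,1) is arithmetic. The space M_k(Γ,χ) consists of the holomorphic functions f on 𝒞 with

$$f(tv)=t^{-k}f(v),\qquad f(\gamma v)=\chi(\gamma)f(v)\qquad(t\in\mathbb C^\times,\ \gamma\in\Gamma).\tag{1}$$

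Let M_*(Γ) be the algebra of forms of integral weight and trivial character. It is *free* if it is a polynomial ring. The Baily–Borel compactification X_Γ = Proj M_*(Γ) is then a weighted projective space.

### Previous results

- For the orthogonal groups O(2,n), Vinberg and Shvartsman [VS] showed that freeness forces n ≤ 10 in the non-cocompact case.
- For the ball, Wang and Williams [WW] constructed more than forty free algebras, reaching n = 5. They conjectured that none exists for n > 5 ([WW, Conjecture 8.1], restated in [MO, §1]).
- The best general bound is due to Maeda and Ohara [MO]. Over imaginary quadratic fields of odd discriminant they exclude n > 99, or n > 154 for ℚ(√−3).
- Nakano and Matsukawa [NM] showed that the ordinary projective space ℙⁿ is not an arithmetic X_Γ for n ≥ 6.

### New results

Let ω = e^{2πi/3} and 𝓔 = ℤ[ω]. Let I_{n,1} be 𝓔^{n+1} with the form −|z₀|² + |z₁|² + … + |z_n|². Put Γ_n = U(I_{n,1}) and X_n = X_{Γ_n}.

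**Theorem A.** *For 2 ≤ n ≤ 7 the algebra M_\*(Γ_n) is free, with generators of the following weights.*

| n | weights |
|---|---|
| 2 | 6, 12, 18 |
| 3 | 6, 12, 18, 30 |
| 4 | 6, 12, 18, 24, 30 |
| 5 | 6, 12, 18, 18, 24, 30 |
| 6 | 6, 12, 12, 18, 18, 24, 30 |
| 7 | 6, 6, 12, 12, 18, 18, 24, 30 |

The case n = 2 is due to Feustel and Holzapfel and is our starting point. The cases n = 3, 4 correspond to binary sextics and cubic surfaces, and we claim no novelty for them (for n = 4 see [WW, Theorem 5.19]). The cases n = 6, 7 disprove the conjecture.

**Theorem B.** *Let n ≥ 6 and let Γ ⊂ U(n,1) be an arithmetic lattice. Suppose that either*

*(a) M_\*(Γ) is free, or*

*(b) Γ is not cocompact and X_Γ is a weighted projective space.*

*Then n ≤ 7, and Γ is conjugate to a subgroup of Γ_n (modulo scalars in case (b)).*

So the maximal dimension is exactly 7. There is no congruence hypothesis and no restriction on the field, and (a) includes cocompact lattices.

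Ma, Ohashi and Taki [MOT] proved that 22 of the 24 moduli spaces 𝓜_{r,a} of K3 surfaces with a non-symplectic symmetry of order 3 are rational. Theorem A settles the other two.

**Corollary C.** *The spaces 𝓜_{8,7} and 𝓜_{10,6} are rational.*

### Method

Cléry and van der Geer [CG] determine modules of modular forms for n = 2 using one form ζ that vanishes exactly on certain mirrors. They expand forms along a mirror and at the cusp, and divide by ζ. We show that ζ⁶ is the bottom of a tower of forms Δ₂, …, Δ₇ of weights 36, 30, …, 6. The same two expansions, with division by Δ_n, let us climb the tower. Forms are lifted by Mori's argument for ample divisors [M].

For Theorem B we borrow from [VS] the idea that every cusp gives an obstruction. The use of the leading Fourier–Jacobi coefficient is modelled on [W].

### Conventions

Hermitian forms are linear in the first variable. The norm of x is ⟨x,x⟩, and L^# is the Hermitian dual of L. Unimodular means L = L^#. The standard positive definite lattice of rank m is I_m.

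A *reflection* is a nontrivial unitary map of finite order that fixes a hyperplane, its *mirror*, pointwise. A nonzero vector orthogonal to the mirror is a *root*.

We use standard Baily–Borel theory. The variety X_Γ is normal and projective. A cusp has a basis of punctured neighbourhoods that are quotients of horoballs by its stabilizer. The quotient Γ∖𝒞 is Spec M_*(Γ) with the vertex and finitely many curves removed.

## 2. The forms Δ_n

Let L be a unimodular 𝓔-lattice of signature (s,1), with s ≥ 2. By Hasse–Minkowski it contains primitive isotropic vectors. For any such e there is e′ ∈ L with ⟨e,e′⟩ = 1. Since Tr 𝓔 = ℤ, we may take e′ isotropic. Thus

$$L=(\mathcal Ee+\mathcal Ee')\perp M,\qquad \mathcal Ee+\mathcal Ee'\cong I_{1,1},\tag{2}$$

with M positive definite and unimodular. If M has rank at most 5, then M ≅ I_{s−1} by Feit [F]. So for 2 ≤ s ≤ 6 we have L ≅ I_{s,1}, and **Γ_s has one cusp**. Applied to orthogonal complements, this shows that **Γ_n is transitive on vectors of norm 1** for 3 ≤ n ≤ 7.

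A *short mirror* is a hyperplane r^⊥ with r ∈ I_{n,1} of norm 1. It is the mirror of a reflection of order 6 in Γ_n. If two distinct short mirrors meet in 𝔹, then |⟨r,r′⟩| < 1, so r ⊥ r′. Let 𝓗_n be the sum of all short mirrors.

**Proposition 1.** *For 2 ≤ n ≤ 7 there is a form Δ_n ∈ M_{6(8−n)}(Γ_n,χ_n) with divisor 6𝓗_n. The character χ_n has finite order and is trivial on scalars and reflections. For n ≥ 3 its restriction to Γ_{n−1} is χ_{n−1}.*

*Proof.* Regard I_{7,1} as a ℤ-lattice Λ with quadratic form Q(x) = ⟨x,x⟩. It is even, of signature (14,2) and level 3. Its dual is Λ′ = (√−3)^{−1}Λ, so its discriminant is 3⁸. It carries a known automorphic product of weight 6 (see [S]), whose construction we recall.

The function

$$h(\tau)=\eta(\tau)^{-6}\eta(3\tau)^{-6}=q^{-1}+6+O(q)$$

has weight −6 on Γ₀(3), and h(−1/τ) = −27τ^{−6}h(τ/3). In the Weil representation, 𝔢₀ is fixed by Γ₀(3), and the inversion sends it to −3^{−4}∑𝔢_γ. Summing h𝔢₀ over Γ₀(3)∖SL₂(ℤ) therefore gives the modular form

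$$h\,\mathfrak e_0+\sum_{\gamma\in\Lambda'/\Lambda}h_\gamma\,\mathfrak e_\gamma .$$

Here h_γ is the part of h(τ/3) = q^{−1/3} + 6 + … with exponents congruent to −Q(γ) modulo 1. The constant term at 𝔢₀ is 12.

By Borcherds' theorem [B, Theorem 13.3], the lift Ψ is a holomorphic form of weight 6 for O⁺(Λ), with a character of finite order. Its divisor is the sum of the λ^⊥ over the pairs ±λ ∈ Λ with Q(λ) = 1 and the pairs ±λ ∈ Λ′ with Q(λ) = 1/3.

As in [AF], embed 𝒞 in the cone over the orthogonal domain through the ω-eigenspace of Λ⊗ℂ. Let Δ₇ be the restriction of Ψ. Each λ^⊥ restricts to the Hermitian hyperplane λ^⊥ with multiplicity one. The relevant vectors are ur and ur/√−3, where r has norm 1 and u ∈ μ₆/±1. So div Δ₇ = 6𝓗₇.

Now define

$$\Delta_{n-1}=\bigl(\Delta_n/z_n^6\bigr)\big|_{z_n=0}.$$

This raises the weight by 6 and restricts the character. The other short mirrors meeting z_n = 0 are orthogonal to it, so the new divisor is 6𝓗_{n−1}.

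The weight of Δ_n is divisible by 6, so χ_n is trivial on scalars. A reflection in Γ_n has order dividing 6, and Δ_n vanishes to order 0 or 6 on its mirror. So χ_n is trivial on reflections. ∎

## 3. Proof of Theorem A

We prove by induction that χ_n = 1 and that M_*(Γ_n) is as stated.

For n = 2 the ring was determined by Feustel and Holzapfel; see [CG, §7]. The form ζ of [CG, §§7–8] vanishes on a short mirror, and ζ⁶ ∈ M₃₆(Γ₂). Hence ζ⁶/Δ₂ is holomorphic of weight 0, and so constant. Thus χ₂ = 1.

Now let 3 ≤ n ≤ 7. Put χ = χ_n and κ = 6(8−n) > 0. By induction χ is trivial on Γ_{n−1}.

Let k ∈ 6ℤ and let ψ be a power of χ. Define a sheaf 𝓕_k(ψ) on X_n as follows. Its sections over an open set are the holomorphic functions that satisfy (1), with character ψ, on the preimage of that set in 𝒞.

Choose a neat normal subgroup Γ′ ⊂ ker χ of finite index in Γ_n. Forms of weight 1 define an ample line bundle 𝓛 on the normal variety X_{Γ′}, and 𝓕_k(ψ) is a direct summand of the direct image of 𝓛^k. So 𝓕_k(ψ) is coherent. The Enriques–Severi–Zariski lemma [H, III.7.8] gives

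$$H^1(X_n,\mathcal F_k(\psi))=0\qquad(k\ll0).\tag{3}$$

Let 𝓖_k be the corresponding sheaf on X_{n−1}, with trivial character. By induction it is the sheaf 𝒪(k) on a weighted projective space of dimension at least 2. Hence, by [D, §1.4],

$$H^1(X_{n-1},\mathcal G_k)=0\qquad\text{for all }k.\tag{4}$$

The inclusion of the mirror z_n = 0 induces a morphism i: X_{n−1} → X_n.

**Proposition 2.** *The map i is injective, and the following sequence is exact:*

$$0\to\mathcal F_{k-\kappa}(\psi\chi^{-1})\xrightarrow{\ \Delta_n\ }\mathcal F_k(\psi)\xrightarrow{\ z_n=0\ }i_*\mathcal G_k\to0 .$$

*Proof.* **Injectivity of i.** Let b ∈ 𝔹 lie on z_n = 0. The short mirrors through b have orthonormal roots r₁, …, r_s, where r_s is the last basis vector. Write I_{n,1} = I_s ⊥ L′. The stabilizer of b in Γ_n is U(I_s) × G′, where G′ is its stabilizer in U(L′). Its stabilizer in Γ_{n−1} is U(I_{s−1}) × G′.

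Suppose γb′ = b, where γ ∈ Γ_n and b′ also lies on z_n = 0. Then γr_s is a unit multiple of some r_j. After composing γ with an element of U(I_s), we may assume γr_s = r_s, that is, γ ∈ Γ_{n−1}. Since X_{n−1} has only one cusp, i is injective.

**Exactness in the middle.** A section vanishing on z_n = 0 vanishes on all short mirrors, by transitivity. It is invariant under the reflections of order 6, so it vanishes there to order at least 6. It is therefore divisible by Δ_n.

**Surjectivity at b.** The character ψ is trivial on U(I_s) × G′, because U(I_s) is generated by reflections and G′ ⊂ Γ_{n−1}. Use coordinates (x₁,…,x_s,v′) with v′ ∈ L′⊗ℂ.

A germ of 𝓖_k is invariant under U(I_{s−1}) = μ₆^{s−1} ⋊ S_{s−1}. So it is uniquely of the form g(p₁,…,p_{s−1},v′), where g is holomorphic and the p_j are the elementary symmetric functions of x₁⁶, …, x_{s−1}⁶. By uniqueness, g is G′-invariant and weighted homogeneous. Replace each p_j by the j-th elementary symmetric function of x₁⁶, …, x_s⁶. The result is a germ of 𝓕_k(ψ) with the given restriction.

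**Surjectivity at the cusp.** Put m = n−1 ≥ 2. Write I_{n,1} = (𝓔e+𝓔e′) ⊥ I_m, with I_{n−1,1} the complement of the last vector of I_m. Use coordinates v = we + e′ + z, so that the ball is 2 Re w + |z|² < 0.

The stabilizer of the cusp is μ₆ × P. The group P is generated by U(I_m) and the translations

$$(w,z)\mapsto(w+x-\langle z,y\rangle,\ z+y),\qquad y\in\mathcal E^m,\quad x\in\omega|y|^2+\sqrt{-3}\,\mathbb Z .$$

The translations are generated by those for which y has at most one nonzero coordinate. These are conjugate into Γ_{n−1}, because m ≥ 2. So ψ is trivial on μ₆ × P, and the stalk of 𝓕_k(ψ) is the ring of P-invariant holomorphic functions on small horoballs.

Such a function has a Fourier–Jacobi expansion ∑_{j≥0} φ_j(z)e^{2πjw/√3}, where

$$\varphi_j(z+y)=\exp\!\Big(\tfrac{2\pi j}{\sqrt3}\big(\langle z,y\rangle-\omega|y|^2\big)\Big)\varphi_j(z).\tag{5}$$

The factor is a product over the coordinates. So the solutions of (5) form the space T_j^{⊗m}, where T_j is the space of solutions in one variable.

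A horoball modulo translations is a punctured neighbourhood of the zero section in a negative line bundle on (ℂ/𝓔)^m. Contract that section and divide by U(I_m). This identifies the stalk with the analytic local ring at the vertex of

$$\operatorname{Spec}\bigoplus_{j\ge0}(R_j^{\otimes m})^{S_m},\qquad R_j=T_j^{\mu_6}.$$

The stalk of 𝓖_k has the same description with m−1 in place of m. A surjection of these graded rings is a closed immersion of cones, so it induces a surjection of analytic local rings. It therefore suffices to show that restriction is surjective in each degree j.

Let σ and ℘ be the Weierstrass functions of the lattice 𝓔. Its quasi-period map is y ↦ 2πȳ/√3, and the transformation law of σ is exactly (5) with j = 1. Thus T₁ = ℂσ. Since σ is odd, R₁ = 0. As m−1 ≥ 1, the target is zero in degree 1.

The functions σ²℘ ∈ R₂ and σ³℘′ ∈ R₃ do not vanish at 0. So for j ≠ 1, the φ ∈ R_j with φ(0) ≠ 0 are dense in R_j. Restriction sends φ^{⊗m} to φ(0)φ^{⊗(m−1)}, and these tensors span the target. ∎

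By (4) and Proposition 2, the map H¹(𝓕_{k−κ}(ψχ^{−1})) → H¹(𝓕_k(ψ)) is surjective for all k and ψ. Since κ > 0, (3) shows that all these groups vanish. Hence

$$M_k(\Gamma_n,\psi)\longrightarrow M_k(\Gamma_{n-1})$$

is surjective.

Taking k = 0 and ψ = χ gives a nonzero form of weight 0 and character χ. It is constant, so χ = 1. Taking ψ = 1 now gives

$$M_*(\Gamma_n)/(\Delta_n)\cong M_*(\Gamma_{n-1}).$$

So M_*(Γ_n) is generated by Δ_n and lifts of the n generators of M_*(Γ_{n−1}). Its Krull dimension is n+1, so it is free. The new generator has weight 6(8−n). This proves Theorem A. ∎

**Proof of Corollary C.** By [MOT], 𝓜_{r,a} is a Zariski open subset of U(T)∖𝔹. Here T is the orthogonal complement of the invariant lattice in H² of the K3 surface. It is an 𝓔-module of ℤ-rank 22−r and discriminant 3^a.

Since H² is unimodular, ω acts trivially on T′/T. Thus T′ ⊂ (√−3)^{−1}T. In our two cases 22−r = 2a, so equality holds. This says that T is, up to sign, the trace lattice of a unimodular Hermitian lattice. Its signature is (6,1) or (5,1). By §2, the spaces 𝓜_{8,7} and 𝓜_{10,6} are open in

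$$X_6=\mathbb P(1,2,2,3,3,4,5)\qquad\text{and}\qquad X_5=\mathbb P(1,2,3,3,4,5),$$

which are rational. ∎

## 4. Reflections

The next two lemmas are standard; compare [VS] and [NM, §2].

**Lemma 3.** *Let G act faithfully and properly discontinuously on a connected complex manifold Z, with smooth quotient. Let G_r be the subgroup generated by the elements that fix a hypersurface pointwise. Then G_r∖Z → G∖Z is an unramified covering with group G/G_r.*

*Proof.* By Chevalley–Shephard–Todd, every stabilizer lies in G_r. So G/G_r acts freely on G_r∖Z. ∎

In case (a) of Theorem B, Γ∖𝒞 is smooth and simply connected. So Γ is generated by reflections.

In case (b), the smooth locus of X_Γ with the cusps removed is simply connected. So the image of Γ in PU(n,1) is generated by images of reflections. We replace Γ by the group these reflections generate.

**Lemma 4.** *Let Γ ⊂ U(n,1) be generated by reflections, and suppose its image in PU(n,1) is an arithmetic lattice. Then Γ has finite index in U(L), for a Hermitian lattice L over a CM extension E/F. The space V = L⊗ℚ is definite at all real places of F but one.*

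*Proof.* By the classification of arithmetic groups, the image lies in the rational points of the adjoint unitary group of a central simple E-algebra 𝒜 ⊂ End(ℂ^{n,1}) with an involution of the second kind. By Skolem–Noether, each reflection s ∈ Γ has a scalar multiple λs in 𝒜.

The number λ is the only multiple root of the reduced characteristic polynomial of λs. So λ ∈ E and s ∈ 𝒜. The element s−1 has rank one, so 𝒜 = End_E(V) is split and Γ ⊂ U(V).

The determinants of elements of Γ are roots of unity in E. Hence Γ is commensurable with SU(L₀) for any lattice L₀ in V. Take L = ∑_γ γL₀, which is a finite sum. ∎

## 5. Proof of Theorem B when F = ℚ

This case includes all non-cocompact groups. We use only that X_Γ is a weighted projective space. Let 𝒪 be the ring of integers of E, and put m = n−1 ≥ 5.

### 5.1. The condition at a cusp

**Proposition 5.** *Let e ∈ V be nonzero and isotropic. The reflections in Γ that fix e generate a group acting irreducibly on W = (e^⊥/Ee)⊗_Eℂ.*

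*Proof.* Let c be the cusp and P its stabilizer in the image of Γ in PU(n,1). Let P_r be the subgroup generated by reflections, and let U be a small horoball.

Weighted projective spaces have quotient singularities. So c has a neighbourhood Ω/μ inside (P∖U) ∪ {c}, where Ω is a ball in ℂⁿ and μ is a finite linear group without reflections. Let Ω° be the set of nonzero points of Ω with trivial stabilizer. Its complement has codimension at least 2, so it is simply connected.

Let Z ⊂ U be the preimage of Ω°/μ. The group P permutes the components of Z transitively. The intersection of Z with a sufficiently small horoball is connected and P-stable. So Z is connected. Lemma 3 gives P_r∖Z ≅ Ω°/μ′ for a subgroup μ′ ⊂ μ. In particular, P_r has finite index in P.

Fix a reflection in P. The P_r-orbit of its mirror defines a hypersurface in Ω°. By Remmert–Stein this extends to Ω, where it has an equation. Multiply the μ′-translates of that equation and pull back to Z. After extending across codimension 2, we obtain a P_r-invariant holomorphic function g on a horoball whose zero set is exactly this orbit of mirrors.

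Use coordinates (w,z) as in §3, with z ∈ W. The mirrors are given by affine equations in z alone. Let φ be the leading Fourier–Jacobi coefficient of g. By Hurwitz's theorem, applied as Re w → −∞, the zero set of φ is the union of these affine hyperplanes. In particular φ is not constant, so its index is positive. It therefore defines an ample divisor on the abelian variety obtained from W by dividing by the translations in P_r.

An ample divisor is stable under only finitely many translations. Our divisor is stable under the orthogonal complement of the roots in the orbit. So the P_r-orbit of every root spans W.

If W had a proper invariant orthogonal decomposition, each root and its whole orbit would lie in one summand. Hence W is irreducible. ∎

The *special genus* of a lattice is its orbit under the finite adelic points of the special unitary group. Call a positive definite 𝒪-lattice *admissible* if, for every M in its special genus, the reflections in U(M) generate an irreducible group.

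For a Γ-stable lattice L and an isotropic vector e, put M(e) = (L∩e^⊥)/(L∩Ee).

**Lemma 6.** *Every lattice in the special genus of M(e) is isometric to some M(ẽ). In particular, M(e) is admissible.*

*Proof.* Split off from V a hyperbolic plane containing e. Extend a special unitary adele g of the complement by the identity on this plane. Strong approximation for SU(V) gives gL = γL with γ ∈ SU(V). Then gM(e) ≅ M(γ^{−1}e). Now apply Proposition 5. ∎

### 5.2. Admissible lattices

We use the following classical facts.

- Hermitian spaces are classified at each finite place by rank and by determinant modulo norms. Globally they are classified by these invariants and the signature, subject to the product formula (Landherr).
- A local Hermitian lattice is an orthogonal sum of lattices of rank at most 2 [J].
- A positive definite unimodular lattice that represents 1, and whose determinant is a norm, lies in the genus of I_m. This follows from the local classification [J].
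- A positive definite lattice is an orthogonal sum of indecomposable sublattices in a unique way (Eichler–Kneser).

**Proposition 7.** *Let M be admissible of rank m ≥ 5. Then 𝒪 = 𝓔 and m ≤ 6, and the special genus of M contains a rescaling of I_m.*

*Proof.* **Step 1.** *Suppose the genus of M contains K₁ ⊥ K₂, with both summands nonzero. Then the special genus contains N^{⊥m} for some N of rank one, and K₁ is a sum of copies of N.*

Write K₁ ⊥ K₂ = gM with g a unitary adele. Correct det g by an adele that acts only on a line in K₂⊗ℚ. This shows that the special genus contains a lattice K₁ ⊥ K₂′.

The reflection group of this lattice is irreducible, so it permutes the indecomposable summands transitively. Some reflection s therefore moves a summand N to a different one. Then s−1 is injective on N, so N has rank one. All the summands are isometric to N.

**Step 2.** *The genus of M contains a decomposable lattice.*

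At each prime p write M_p = A_p ⊥ B_p ⊥ C_p, with A_p and B_p of rank 2. Consider the three families (A_p), (B_p) and (A_p ⊥ B_p). For each family, multiply the norm residue symbols of the determinants over all p. The results are signs ε₁, ε₂ and ε₁ε₂, so at least one equals +1.

That family consists of the localizations of a positive definite lattice K₁ of rank 2 or 4. The complementary family also satisfies the product formula, so it comes from a positive definite lattice K₂. Since m ≥ 5, we have K₂ ≠ 0.

By Steps 1 and 2, some N^{⊥m} is admissible. Multiplying a lattice by a fractional ideal, or rescaling its form, preserves admissibility. So **I_m is admissible**.

**Step 3.** *𝒪 has class number one.*

Suppose 𝔞 is a nonprincipal ideal. With the form xȳ/Nm(𝔞) it is a unimodular lattice N′ not isometric to I₁. The lattice (I₁ ⊥ N′) ⊥ (N′ ⊥ I_{m−3}) lies in the genus of I_m. This contradicts Step 1.

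So every positive definite lattice of rank one is a rescaling of I₁. Let K be positive definite and unimodular, of determinant 1 and rank r with 0 < r < m. Step 1, applied to K ⊥ I_{m−r}, gives

$$K\cong I_r.\tag{6}$$

**Step 4.** *Lattices violating (6).*

Let B be a t × t matrix over 𝒪 with B\*B = cI and c odd. Assume that no column of B is congruent modulo 2 to a vector of norm 1. Give 𝒪^t ⊕ 𝒪^t the norm

$$\tfrac12\big(|2x+By|^2+|y|^2\big)=2|x|^2+2\operatorname{Re}\langle x,By\rangle+\tfrac{c+1}2|y|^2 .$$

This lattice is positive definite and integral, of determinant ((c+1)−c)^t = 1. It has no vector of norm 1, since such a vector has |y|² ≤ 2 and each case is impossible:

- If y = 0, the norm is even.
- If |y|² = 1, then |2x+By|² = 1, contrary to the assumption on the columns.
- If |y|² = 2, then By ≡ 0 mod 2. Hence y ≡ 0 mod 2, which contradicts |y|² = 2.

So (6) forces m ≤ 2t. We choose B as follows.

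- If 2 is not inert, take β ∉ 2𝒪 with |β|² even, and $B=\begin{pmatrix}1&\beta\\ \bar\beta&-1\end{pmatrix}$. Then m ≤ 4.
- If 2 is inert and 𝒪 ≠ 𝓔, the units are ±1. Take B = (β) with β ≢ 0, 1 mod 2. Then m ≤ 2.
- If 𝒪 = 𝓔, take B = (ω^{ij})_{0≤i,j≤2}. Then m ≤ 6.

Only the last case allows m ≥ 5. ∎

Lemma 6 and Proposition 7 give E = ℚ(√−3) and n ≤ 7.

### 5.3. Identifying the group

Choose L maximal among the integral Γ-stable lattices in V. If 𝔞 is an ideal with Nm(𝔞)L^# ⊂ L, then L + 𝔞L^# is integral and Γ-stable, so 𝔞L^# ⊂ L.

It follows that L_p is unimodular at split primes. At the other primes πL_p^# ⊂ L_p, where π is a uniformizer of E_p. There L_p = L₀ ⊥ L₁, with L₀ unimodular and L₁ π-modular.

By Proposition 7, each M(e)_p is a unimodular lattice with its form multiplied by a rational number.

Suppose that L₀ and L₁ are both nonzero at some p. One of them has rank at least 4. It contains a primitive isotropic vector e_p, and this vector lies in an orthogonal summand of rank 2 of that constituent. So (L_p∩e_p^⊥)/𝒪_pe_p still has two Jordan constituents.

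By Witt's theorem and weak approximation for SU(V), the orbit SU(L_p)e_p contains a vector e ∈ V. Then M(e)_p has two Jordan constituents, a contradiction.

We cannot have L₃ = L₁ either, since M(e)₃ would then be √−3-modular. So L becomes unimodular after rescaling the form. By Lemma 6 and Proposition 7, some M(e) is isometric to I_m. Now (2) gives L ≅ I_{n,1}. This proves Theorem B for F = ℚ. ∎

## 6. Proof of Theorem B when F ≠ ℚ

Here Γ is cocompact, so we are in case (a). We derive a contradiction from the covolume, in the manner of Prasad and Yeung's work on fake projective spaces.

Let d = [F:ℚ] ≥ 2. Let D be the discriminant of F, and write the absolute discriminant of E as D²𝔣. Let ε be the quadratic character of E/F, and let ν be the number of roots of unity in E.

### 6.1. An integrality condition

For a cocompact lattice Λ ⊂ U(n,1), define vol(Λ) by

$$\sum_{k\le K}\dim M_k(\Lambda)\sim\operatorname{vol}(\Lambda)\,\frac{K^{n+1}}{(n+1)!}.$$

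It is multiplied by the index on passing to a subgroup. By Hirzebruch proportionality, (n+1)vol(Λ) is the absolute value of the rational Euler characteristic of Λ. If M_*(Γ) is free with weights k_i, then vol(Γ) = 1/∏k_i.

The group Γ∩SU(V) has index dividing ν in Γ. It lies in a principal arithmetic subgroup Λ ⊂ SU(V) defined by maximal parahoric subgroups. Prasad's formula ([P, Theorem 3.7], [BP, §4]) and the functional equation give

$$\operatorname{vol}(\Lambda)=\mathcal R\prod_v e_v,\qquad \mathcal R=2^{-dn}\prod_{j=2}^{n+1}\bigl|L(1-j,\varepsilon^j)\bigr|,$$

where L(s,ε^j) means ζ_F(s) for even j.

The factor e_v is the prime-to-p part of the ratio of the orders of the two finite reductive groups in Prasad's formula. Let q be the size of the residue field at v.

- At a split place, e_v = 1.
- At an inert place, the groups are SU_{n+1} and S(U_a × U_{n+1−a}). So e_v is, up to sign, a Gaussian binomial coefficient at −q.
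- At a ramified place, the first group has the order of Sp_{2r}, with r = ⌊(n+1)/2⌋. The second has the order of Sp_{2a} × SO_{n+1−2a}. So e_v is a Gaussian binomial coefficient at q², multiplied by 1 or by q^{r−a} ± 1.

All the e_v are thus positive integers. Comparing volumes shows that

$$\nu/\mathcal R\ \text{ is a positive integer.}\tag{7}$$

### 6.2. Reduction to two fields

Put 𝔣_j = 1 for even j and 𝔣_j = 𝔣 for odd j. The functional equation gives

$$\mathcal R=\prod_{j=2}^{n+1}\rho_j\,L(j,\varepsilon^j),\qquad \rho_j=(D\mathfrak f_j)^{j-1/2}\Big(\frac{(j-1)!}{(2\pi)^j}\Big)^{d}.$$

The product of the L-values exceeds 1, because ζ_F(j)L(j+1,ε) ≥ ζ_F(j)/ζ_F(j+1) > 1.

Since D^{1/d} ≥ √5, we have ρ₈ > 0.86^d, and ρ_j > 1 for j ≥ 9. Also

$$\prod_{j=2}^7\frac{(j-1)!}{(2\pi)^j}=\frac{24883200}{(2\pi)^{27}}>6.99\cdot10^{-15}.$$

So for every n ≥ 6,

$$\mathcal R>D^{24}\,\mathfrak f^{27/2}\,(6\cdot10^{-15})^d.\tag{8}$$

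For n ≥ 8 the right side may be multiplied by ρ₉.

Euler's totient of ν divides 2d. Hence ν ≤ 12 for d = 2, ν ≤ 18 for d = 3, and ν ≤ 8d² in general. In all cases ν ≤ 3.5^d. From (7) and (8) we obtain

$$D^{24}\,\mathfrak f^{27/2}<(6\cdot10^{14})^d,\tag{9}$$

and so D^{1/d} < 4.13.

We use standard facts on small discriminants (see [O] and the number field tables):

- Totally real fields of degree at least 4 have D^{1/d} > 5.
- The two smallest totally real cubic discriminants are 49 and 81.
- The totally complex quartic discriminants up to 200 are 117, 125, 144 and 189. Those equal to 125 and 144 belong to ℚ(μ₅) and ℚ(μ₁₂).

So either d = 2 and D ∈ {5, 8, 12, 13, 17}, or d = 3 and D = 49. Inequality (9) gives 𝔣 ≤ 8 for D = 5, 𝔣 ≤ 3 for D = 8, and 𝔣 = 1 otherwise.

The fields with D = 13, 17, 49 have narrow class number one, so 𝔣 = 1 is impossible for them. In the other cases D²𝔣 ≤ 200. Hence E = ℚ(μ₅) or E = ℚ(μ₁₂), and ν = 10 or 12.

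### 6.3. The two remaining fields

For both fields the right side of (8) exceeds 2·10^{−3}, and ρ₉ > 10⁴. So n ≥ 8 gives 𝓡 > 20, contradicting (7).

Let n = 6 or 7. Each L-value in 𝓡 is a product of numbers −B_{j,ψ}/j, where j ≤ 8 and ψ is a Dirichlet character of conductor dividing 5 or 12. These numbers are integral at all primes greater than 7. On the other hand,

$$\zeta_{\mathbb Q(\sqrt5)}(-5)=\frac{67}{630},\qquad \zeta_{\mathbb Q(\sqrt3)}(-3)=\frac{23}{60}.$$

So 67 or 23 divides the numerator of 𝓡. This contradicts (7) and completes the proof of Theorem B. ∎
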